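# Harmonic maps of constant energy density on flat domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** I prove that a harmonic map of constant energy density from a connected open subset of $\mathbb R^n$ to a sphere $S^N$ is a trigonometric polynomial, and that its number of frequencies is bounded in terms of $n$ and $N$. Bryant proved that such maps are trigonometric polynomials when $n=2$, and asked in 1994 about higher dimensions. The theorem reduces the local description of flat minimal submanifolds of spheres, in every dimension and codimension, to a finite system of algebraic equations. The proof rests on a rigidity theorem for ordinary differential equations: if the real trajectories of a real algebraic vector field are uniformly bounded and have their spectra in a fixed interval, then they are trigonometric polynomials.

## 0. Introduction

A map $f$ from a Riemannian manifold to the unit sphere $S^N\subset\mathbb R^{N+1}$ is harmonic, with energy density $\|df\|^2$ equal to a constant $\lambda$, exactly when
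$$\Delta f=\lambda f,\qquad (f,f)=1, \tag{1}$$
where $\Delta$ is the non-negative Laplacian. Every minimal isometric immersion into $S^N$ is such a map [T]. The system (1) has one equation too many, and the basic problem is to decide whether its local solutions are rigid enough to be written down.

Suppose that the domain is a simply connected piece of an $n$-dimensional space form of curvature $K$. When $K>0$, the solutions are restrictions of harmonic polynomials. This goes back to Calabi [Ca] and Wallach [W] for minimal immersions, and is due to Bryant [Br2] in general.

When $K=0$ and $n=2$, Bryant [Br1] showed that the solutions are trigonometric polynomials; minimal immersions of the plane had been studied by Kenmotsu [Ke]. In [Br2, §3.7], Bryant asked whether this persists for $n\ge3$. Moore [M] had determined the flat minimal $n$-manifolds in $S^{2n-1}$. The work of Park and Urakawa [PU] and of Lü, Wang and Xie [LWX] treats flat tori, whose eigenspaces are finite dimensional to begin with. As far as I know, the question itself has remained open for every $n\ge3$. Theorem 1 answers it affirmatively.

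Here is the source of the difficulty. A solution with $\lambda=1$ is the Fourier transform of a vector-valued distribution on the unit sphere of $\mathbb R^n$, whose convolution square must be a point mass at the origin. In the plane, a non-zero vector is a sum of two unit vectors in at most one way, up to order. When $n\ge3$ there is an $(n-2)$-sphere of ways, and their contributions can cancel. For instance, the product of unit quaternions
$$f(x)=e^{\mathbf i x_1}\,e^{\mathbf j x_2}\,e^{\mathbf i x_3} \tag{2}$$
solves (1) with $\lambda=3$. It has eight frequencies but only four components, so its Fourier coefficients are not orthogonal.

My approach is to study all solutions at once. In §1, Bryant's identities for the derivatives of $f$ are used to show that the solutions generically form finite-dimensional algebraic families. This reduces Theorem 1 to Theorem 2, a statement about a single algebraic vector field.

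Theorem 2 is proved in §§2–3. The lowest frequency of a band-limited function is a valuation. I construct an infinitesimal deformation of a generic trajectory that multiplies each function, to leading order, by its valuation, and show that this deformation is tangent to a canonical real algebraic fibration. The real fibers are bounded, so they define invariant inner products. These inner products have valuation zero, which forces them to be constant in time.

Consequences and examples are in §4. Bryant's companion question for $K<0$ is not settled here.

## 1. Solutions on flat domains

**Theorem 1.** *For all $n$ and $N$ there is an integer $M(n,N)$ with the following property. Let $U\subset\mathbb R^n$ be open and connected, and let $f:U\to S^N$ be harmonic with constant energy density $\lambda$. Then*
$$f(x)=\sum_{\xi\in\Xi}a_\xi\,e^{i\xi\cdot x},\qquad a_\xi\in\mathbb C^{N+1},$$
*where $\Xi$ is a set of at most $M(n,N)$ vectors $\xi\in\mathbb R^n$ with $|\xi|^2=\lambda$.*

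If $\lambda=0$ then $f$ is constant, so I rescale and take $\lambda=1$. The components of $f$ are eigenfunctions, hence real-analytic.

### 1.1. Bounds for the derivatives

Let $f$ be a real formal power series with $\Delta f=f$ and $(f,f)=1$. Since
$$-\tfrac12\Delta|\nabla^mf|^2=|\nabla^{m+1}f|^2-|\nabla^mf|^2,$$
induction gives $|\nabla^mf|^2=1$ for all $m$. This is the flat version of the argument in [Br2, §3.5]. The series therefore converges everywhere and defines a solution on $\mathbb R^n$ with
$$|\partial^\alpha f|\le1\quad\text{for all }\alpha. \tag{1}$$
Thus real formal, local and global solutions are the same thing.

### 1.2. Finite type

Let $\mathcal P$ be the real polynomial ring in variables $f^a_\alpha$ standing for the derivatives $\partial^\alpha f^a$, with its derivations $\partial_1,\dots,\partial_n$. Let $I\subset\mathcal P$ consist of the polynomials that vanish on the Taylor coefficients of every real solution. Translates of solutions are solutions, so $I$ is a radical differential ideal. By the Ritt–Raudenbush theorem [R], it is a finite irredundant intersection of prime differential ideals $\mathfrak p_i$.

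Fix $i$ and put $R=\mathcal P/\mathfrak p_i$. A real point of $R$, meaning an algebra homomorphism $R\to\mathbb R$, is a formal solution, so it satisfies (1).

Every non-zero element of $R$ is non-zero at some real point. Indeed, given $p\notin\mathfrak p_i$, choose $q\notin\mathfrak p_i$ lying in all the other $\mathfrak p_j$. Then $pq$ is non-zero at some solution. The kernel of evaluation at that solution contains one of the $\mathfrak p_j$, and this can only be $\mathfrak p_i$.

**Lemma 1.** *There is a non-zero $s\in R$ such that $R[1/s]$ is finitely generated.*

*Proof.* I use the classical ranking of Riquier and Ritt. Order the variables lexicographically by $(|\alpha|,a,\alpha)$. Call a variable *principal* if its image in $R$ is algebraic over the field generated by the lower variables, and *parametric* otherwise.

For a principal variable $w$, take a relation $F(w)=0$ of least degree whose coefficients are polynomials in lower variables. Then $S_w=F'(w)\ne0$ in $R$. Differentiating the relation shows that, for $\beta\neq0$, the element $S_w\,\partial^\beta w$ is a polynomial in variables lower than $\partial^\beta w$.

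By Dickson's lemma, all principal variables are derivatives of finitely many of them, say $w_1,\dots,w_l$. Let $s=\prod S_{w_j}$, and let $R'$ be generated by the variables up to the highest $w_j$. Then $R[1/s]$ is the polynomial ring over $R'[1/s]$ in the remaining parametric variables.

There is a real point with $s\ne0$. If a parametric variable remained, its value at that point could be changed to $2$, contradicting (1). Hence $R[1/s]=R'[1/s]$. ∎

Compactness of sets of jets has also been used, for a different local problem, by Qian and Tao [QT].

### 1.3. Reduction to one vector field

For a derivation $\partial$, write $H_M(p)=\det(\partial^{\,i+j}p)_{0\le i,j<M}$. This is the Wronskian of $p,\dots,\partial^{M-1}p$. If it vanishes in an integral domain, then so does $H_{M'}(p)$ for every $M'\geq M$.

**Theorem 2.** *Let $Y$ be a smooth irreducible affine variety over $\mathbb R$ with a real point, and let $\partial$ be a derivation of $\mathbb R[Y]$. Let $R\subset\mathbb R[Y]$ be a $\partial$-stable subalgebra such that $\mathbb R[Y]=R[1/s]$ for some $s\in R$. Suppose that for each $p\in R$ there are constants $C$ and $\tau\ge1$ with*
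$$|\partial^mp|\le C\tau^m\quad\text{on }Y(\mathbb R),\quad\text{for all }m\ge0. \tag{2}$$
*Then for each $p\in R$ there is an $M$ with $H_M(p)=0$.*

*Deduction of Theorem 1.* Take $R=\mathcal P/\mathfrak p_i$ and $\partial=\partial_j$. After multiplying the element $s$ of Lemma 1 by a suitable factor, $Y=\operatorname{Spec}R[1/s]$ is smooth. It has a real point, and (2) follows from (1) and the Leibniz rule.

Apply Theorem 2 for the finitely many choices of $i$, $j$ and $p=f^a$. This gives one $M$, depending only on $n$ and $N$, for which all the determinants $H_M(f^a)$ lie in $I$.

Let $g$ be a component of a solution, and write $x=(x_1,x')$. For each $x'$, the function $g(\cdot,x')$ satisfies a linear equation of order less than $M$ with constant coefficients. Being bounded, it is a trigonometric polynomial with fewer than $M$ frequencies.

Let $b_\omega(x')$ be its coefficient at the frequency $\omega$. This is the mean value of $g\,e^{-i\omega x_1}$ in $x_1$. By (1), all its derivatives are bounded by $1$, so it is analytic in $x'$. If $M$ of the functions $b_\omega$ were not identically zero, they would all be non-zero at some common point. So fewer than $M$ frequencies in $x_1$ occur altogether.

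The same holds in each variable. Thus $f$ is a trigonometric polynomial with at most $(N+1)M^n$ frequencies, and $\Delta f=f$ puts them on the unit sphere. ∎

## 2. A valuation on band-limited functions

This section contains the two facts about functions of one variable on which Theorem 2 depends, Propositions 1 and 2. All derivations in it are $\mathbb C$-linear.

### 2.1. The lowest frequency

Let $\mathcal B$ be the ring of entire functions $g(t)=\langle T,e^{i\xi t}\rangle$, where $T$ is a compactly supported distribution on the real $\xi$-line. The support of $T$ is the *spectrum* of $g$. By the Paley–Wiener–Schwartz theorem, the elements with spectrum in $[-\tau,\tau]$ are the entire functions of exponential type at most $\tau$ with polynomial growth on the real axis.

Let $v(g)$ be the least point of the spectrum, with $v(0)=\infty$. For $g\ne0$,
$$\limsup_{r\to\infty}\frac{\log|g(re^{i\theta})|}{r}=-v(g)\sin\theta\qquad(0<\theta<\pi), \tag{1}$$
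and for almost every $\theta$ the upper limit is a limit. This is the Ahlfors–Heins theorem [Bo, Ch. 7], applied to the bounded function $e^{-iv(g)t}(t+i)^{-m}g(t)$ on the upper half-plane for large $m$, together with the continuity of the indicator function.

In particular $v(gh)=v(g)+v(h)$, which is Titchmarsh's theorem. So $v$ extends to a valuation, trivial on $\mathbb C$, of the fraction field $\Omega$ of $\mathcal B$. The valuation of a vector will mean the least valuation of its components.

**Lemma 2.** *For $g\in\Omega$, one has $v(g')=\max_{\kappa\in\mathbb C}v(g-\kappa)$.*

*Proof.* The inequality $v(g')\ge v(g)$ holds in $\mathcal B$, hence in $\Omega$ by the quotient rule. It applies equally to $g-\kappa$.

For the converse, write $g=a/b$ with $a,b\in\mathcal B$, and assume that $\delta=v(g')$ is finite. Choose a ray on which the limit (1) exists for $b$. On this ray $|g'|\le e^{(-\delta+o(1))\operatorname{Im}t}$. Let $\kappa$ be the limit of $g$ along the ray if $\delta>0$, and let $\kappa=0$ otherwise. Integration gives $|g-\kappa|\le e^{(-\delta+o(1))\operatorname{Im}t}$. Applying (1) to $a-\kappa b$ yields $v(g-\kappa)\ge\delta$. ∎

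The next lemma is the usual Wronskian argument, carried out to leading order.

**Lemma 3.** *Let $y_1,\dots,y_r$ be non-zero vectors over $\Omega$ such that $v(\sum\kappa_iy_i)=\min\{v(y_i):\kappa_i\ne0\}$ for all $\kappa\in\mathbb C^r$. Then for all $b\in\Omega^r$,*
$$\min_{0\le j<r}v\Big(\sum_ib_i\,y_i^{(j)}\Big)=\min_i\big(v(b_i)+v(y_i)\big).$$

*Proof.* Call the right side $\mu$. By Lemma 2 the left side is at least $\mu$. Suppose that it is larger, and use induction on $r$. After renumbering and dividing by $b_1$, I may assume that $b_1=1$ and $\mu=v(y_1)$.

Differentiating the $j$-th sum and subtracting the next one gives
$$v\Big(\sum_{i\ge2}b_i'\,y_i^{(j)}\Big)>\mu\qquad(j<r-1).$$
By induction, $v(b_i')+v(y_i)>\mu$ for $i\geq 2$. Lemma 2 now provides constants $\kappa_i$, with $\kappa_1=1$, such that $v(b_i-\kappa_i)+v(y_i)>\mu$. Hence $v(\sum\kappa_iy_i)>v(y_1)$, contrary to hypothesis. ∎

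### 2.2. Euler derivations

I will say that a derivation $E$ is *Euler at* an element $g\neq0$ if
$$v\Big(\frac{Eg}{g}-v(g)\Big)>0, \tag{2}$$
and that it is an *Euler derivation* if this holds for every non-zero $g$ in its domain. The model is the derivation of $\mathbb C(t,e^{i\gamma t})$ that kills $t$ and multiplies $e^{i\gamma t}$ by $\gamma$. If $E$ is an Euler derivation, $g\neq0$ and $Eg=\gamma g$, then $v(g)=\gamma$.

**Proposition 1.** *Let $L\subset\Omega$ be a field, finitely generated over $\mathbb C$ and closed under $d/dt$. Let $\mathcal T$ be the space of derivations $L\to\Omega$ that commute with $d/dt$. Suppose that $\mathcal T$ contains an $\Omega$-basis of $\operatorname{Der}(L,\Omega)$. Then $\mathcal T$ is the complex span of that basis, and it contains an Euler derivation.*

*Proof.* If $e_1,\dots,e_d$ is the basis, the commutator of $d/dt$ with $\sum c_ie_i$ is $\sum c_i'e_i$. This proves the first assertion.

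For fixed $g$, condition (2) defines an affine subspace of the finite-dimensional space $\mathcal T$. So it is enough to satisfy (2) for all $g$ in a given finite set $G\subset L^\times$.

First, for any finite subset of $L^\times$ there is a derivation $E_0:L\to L$ that is Euler at its elements, though it need not commute with $d/dt$. By Hironaka's theorem [H], there is a smooth projective model of $L$ on which the divisors of these elements are supported in a simple normal crossing divisor. Let $x_1,\dots,x_l$ be local equations for the components through the center of $v$. Complete them to étale coordinates and set
$$E_0=\sum_{j\le l}v(x_j)\,x_j\frac{\partial}{\partial x_j}.$$
Each given element is a Laurent monomial in $x_1,\dots,x_l$ times a unit of the local ring at the center. Since $E_0$ maps that ring into its maximal ideal, (2) follows.

Choose $E_0$ to be Euler at each $g\in G$ and at the non-zero elements among $(g'/g)^{(j)}$, for $g\in G$ and $0\le j<d$. The latter have non-negative valuation, so their images under $E_0$ have positive valuation.

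For $e\in\mathcal T$, put $y(e)=(eg/g)_{g\in G}$. Choose the basis $e_i$ of $\mathcal T$ adapted to the filtration by $v(y(e))$. Then the non-zero vectors among $y_i=y(e_i)$ satisfy the hypothesis of Lemma 3. Write $E_0=\sum c_ie_i$ with $c_i\in\Omega$, and put $S_j=\sum c_i\,y_i^{(j)}$. Because the $e_i$ commute with $d/dt$,
$$S_0=(E_0g/g)_{g\in G},\qquad S_j=\big(E_0\big((g'/g)^{(j-1)}\big)\big)_{g\in G}\quad(j\ge1).$$
Thus $S_0$ is a constant vector plus a vector of positive valuation, and $v(S_j)>0$ for $1\le j\le d$. It follows that
$$\sum c_i'\,y_i^{(j)}=S_j'-S_{j+1}$$
has positive valuation for $j<d$.

By Lemma 3, $v(c_i')+v(y_i)>0$ for all $i$. By Lemma 2, there are constants $\kappa_i$ with $v(c_i-\kappa_i)+v(y_i)>0$. Then $E=\sum\kappa_ie_i$ satisfies $v(y(E)-S_0)>0$, so it is Euler at every $g\in G$. ∎

### 2.3. Exponents do not accumulate

The next proof adapts the theorem of Grigor'ev and Singer [GS] that the exponents of a generalized power series solving an algebraic differential equation have no finite limit point. It uses Kaplansky's device of choosing a polynomial of least degree along a pseudo-convergent sequence.

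**Proposition 2.** *Let $L\subset\Omega$ be a field containing $\mathbb C$ and closed under $d/dt$, and let $E:L\to L$ be an Euler derivation commuting with $d/dt$. Let $g\in L$ satisfy $P(g,g',\dots,g^{(d)})=0$ for a non-zero complex polynomial $P$. If $v$ is bounded above on the non-zero elements of $\mathbb C[E]\,g$, then $q(E)g=0$ for some non-zero polynomial $q$.*

*Proof.* Suppose not. Define
$$g_0=g,\qquad \gamma_m=v(g_m),\qquad g_{m+1}=(E-\gamma_m)g_m.$$
The $\gamma_m$ increase strictly to a finite limit $\gamma_\infty$. Put $\mathbf g_m=(g_m,g_m',\dots,g_m^{(d)})$ and $\mathbf g=\mathbf g_0$. Then $\mathbf g_m=\prod_{j<m}(E-\gamma_j)\,\mathbf g$ and $v(\mathbf g_m)=\gamma_m$.

*Step 1: a larger field.* I use the main theorem of [ADH] in the following form. A valued field of residue characteristic zero, with a derivation preserving the maximal ideal of its valuation ring, has a spherically complete immediate extension to which the derivation extends with the same property. Here *immediate* means that the value group and residue field are unchanged, and *spherically complete* means that every chain of closed balls has a common point.

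Apply this to $(L,E)$, and call the extension $\widehat L$. Each non-zero element of $\widehat L$ has the form $h(1+\epsilon)$ with $h\in L$ and $v(\epsilon)>0$, so $E$ is still an Euler derivation. I will not need to extend $d/dt$.

For $\gamma\in\mathbb R$, the map $E-\gamma$ preserves valuations on $\{y\in\widehat L:v(y)>\gamma\}$. It also maps this set onto itself. Indeed, given $h$ in the set, the non-empty subsets defined by $v((E-\gamma)y-h)\ge\delta$, for $\delta>\gamma$, form a chain of balls. At a common point $y$, the error $e=(E-\gamma)y-h$ has maximal valuation. If $e\neq0$, then $y-e/(v(e)-\gamma)$ would do better.

*Step 2: truncations.* I claim that there are vectors $\mathbf r_m$ over $\widehat L$ and constants $\kappa_m\ne0$ such that
$$v(\mathbf r_m-\kappa_m\mathbf g_m)>\gamma_m, \tag{3}$$
and such that $\mathbf a_m=\mathbf g-\mathbf r_m$ is a sum of eigenvectors of $E$ with eigenvalues $\gamma_0,\dots,\gamma_{m-1}$.

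Start with $\mathbf r_0=\mathbf g$. Given $\mathbf r_m$, use Step 1 to solve
$$(E-\gamma_m)\mathbf r_{m+1}=(E-\gamma_m)\mathbf r_m,\qquad v(\mathbf r_{m+1})>\gamma_m.$$
Then $\mathbf a_{m+1}$ has the required form, so $\prod_{j\le m}(E-\gamma_j)\,\mathbf r_{m+1}=\mathbf g_{m+1}$. On an element of valuation $\delta>\gamma_m$, this operator acts to leading order as the non-zero constant $\prod_{j\le m}(\delta-\gamma_j)$. This gives (3) for $m+1$.

For any non-zero $\ell\in L^{d+1}$,
$$v(\ell\cdot\mathbf r_m)=v(\ell)+\gamma_m\quad\text{for all large }m. \tag{4}$$
To see this, apply Lemma 3 to any $d+1$ of the $g_m$, whose valuations are distinct. It shows that the corresponding vectors $\mathbf g_m/g_m$ are linearly independent over the residue field. So at most $d$ indices satisfy $v(\ell\cdot\mathbf g_m)>v(\ell)+\gamma_m$, and (4) follows from (3).

*Step 3: a polynomial of least degree.* Call a non-zero complex polynomial $H$ in $d+1$ variables *stable* if
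$$v\big(H(\mathbf a_m)-H(\mathbf g)\big)>v\big(H(\mathbf g)\big)\quad\text{for all large }m.$$
Non-zero constants are stable. Stability implies $H(\mathbf g)\ne0$, so $P$ is unstable. Let $Q$ be an unstable polynomial of least degree.

Write $H_\alpha$ for the partial derivatives of $H$. If $H$ is non-constant and $\deg H\le\deg Q$, its non-zero first partials are stable. Hence $\sigma(H)=\min_{|\alpha|=1}v(H_\alpha(\mathbf g))$ is finite. I claim that, for all large $m$,
$$v(H_\alpha(\mathbf g))+(|\alpha|-1)\gamma_m>\sigma(H)\qquad(|\alpha|\ge2), \tag{5}$$
$$v\big(H(\mathbf a_m)-H(\mathbf g)\big)=\sigma(H)+\gamma_m. \tag{6}$$
Equation (6) follows from (4), (5) and Taylor's formula at $\mathbf g$. Inequality (5) is trivial when $H$ is linear. In general, let $F$ be a non-constant first partial of $H$. By induction on the degree, and since $F$ is stable, for $\beta\ne0$ and large $m$,
$$v(F_\beta(\mathbf g))+|\beta|\gamma_m\ \ge\ \sigma(F)+\gamma_m\ =\ v\big(F(\mathbf a_m)-F(\mathbf g)\big)\ >\ v(F(\mathbf g))\ \ge\ \sigma(H).$$
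This proves (5).

*Step 4: the contradiction.* Since $Q$ is unstable, (6) gives $v(Q(\mathbf g))\ge\sigma(Q)+\gamma_m$ for infinitely many $m$. The $\gamma_m$ increase strictly, so the inequality is strict for every $m$. Therefore $v(Q(\mathbf a_m))=\sigma(Q)+\gamma_m$ for large $m$.

On the other hand, $Q(\mathbf a_m)$ is a sum of eigenvectors of $E$, whose eigenvalues are sums of at most $\deg Q$ of the numbers $\gamma_0,\dots,\gamma_{m-1}$. Its valuation is one of these eigenvalues, so
$$\sigma(Q)+\gamma_m=\gamma_{j_1}+\dots+\gamma_{j_l},\qquad j_i<m,\quad l\le\deg Q.$$
Pass to a subsequence on which $l$ is fixed and each $j_i$ either is constant or tends to infinity. Subtracting this equation from its limit gives
$$\gamma_\infty-\gamma_m=\sum_{j_i\to\infty}(\gamma_\infty-\gamma_{j_i}).$$
The left side is positive, so the sum is not empty. But each of its terms exceeds the left side, which is impossible. ∎

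## 3. Band-limited algebraic flows

I now prove Theorem 2, using its notation throughout.

### 3.1. The flow and its generic points

For $w\in Y(\mathbb R)$ and $p\in R$, put
$$p(w,t)=\sum_{m\geq0}\partial^mp(w)\,\frac{t^m}{m!}.$$
This is entire in $t$, and $p\mapsto p(w,t)$ is a ring homomorphism. For real $t$ outside the discrete set where $s(w,t)=0$, it defines a point $\phi_t(w)\in Y(\mathbb R)$. The maps $\phi_t$ obey the group law wherever they are defined. The hypothesis with $m=0$ now gives $|p(w,t)|\le C$ for all real $t$.

Since $Y$ is smooth and has a real point, $Y(\mathbb C)$ is irreducible. Embed $Y$ in affine space with coordinates $y_1,\dots,y_e$. Choose a countable field $k\subset\mathbb R$ over which the following are all defined: $Y$, $\partial$, $s$, a countable spanning set of $R$, and the element of $R$ for which the conclusion is sought. Put $R_0=R\cap k[Y]$.

Call a point of $Y(\mathbb C)$ *generic* if it lies in no proper $k$-subvariety. The automorphisms of $\mathbb C$ over $k$ act transitively on generic points. If an irreducible subvariety contains one generic point, then generic points are Zariski dense in it.

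Fix a generic real point $z$, which exists by Baire's theorem, and write $\hat p(t)=p(z,t)$. The map $p\mapsto\hat p$ is injective on $R_0$, so it extends to an embedding $k(Y)\to\Omega$. Call a real number $t$ *good* if $\phi_t(z)$ is defined and generic. All but countably many $t$ are good.

### 3.2. Variations of a trajectory

Choose real-analytic coordinates $u$ on $Y$, centered at $z$ and scaled to be holomorphic near the polydisc $|u_i|\le2$. For $p\in\mathbb R[Y]$ and small $t$, expand along the local flow:
$$p(u,t)=\sum_\alpha p_\alpha(t)\,u^\alpha.$$

**Lemma 4.** *If $p\in R$ and $\tau$ is as in Theorem 2, then every $p_\alpha$ belongs to $\mathcal B$ and has spectrum in $[-\tau,\tau]$.*

*Proof.* Let $h$ be holomorphic on the polydisc, bounded there by $B$, and bounded by $A\le B$ on the real cube $|u_i|\le1$. Its Taylor coefficients satisfy
$$|h_\alpha|\le C_\alpha\,A\,\big(1+\log(B/A)\big)^{2|\alpha|}. \tag{1}$$
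Indeed, a Taylor polynomial of degree $O(1+\log(B/A))$ approximates $h$ to within $A$ on the cube, and Markov's inequality applies to this polynomial.

Cauchy's estimates for the local flow give $|\partial^mp|\le C_1^{m+1}m!$ on the polydisc. By (1), the $\alpha$-th Taylor coefficient of $\partial^mp$ is $O((m+1)^{4|\alpha|}\tau^m)$. Hence $p_\alpha$ is entire of exponential type at most $\tau$.

For real $t$, cut the series defining $p(u,t)$ at $m=\lceil6\tau(1+|t|)\rceil$. The tail is bounded on the real cube, independently of $t$, and so is its contribution to $p_\alpha(t)$. The initial part is therefore uniformly bounded on the cube. On the polydisc it is at most $\exp(C_2(1+|t|)^2)$. By (1) again, $p_\alpha(t)=O((1+|t|)^{4|\alpha|})$, and the Paley–Wiener–Schwartz theorem applies. ∎

Let $J_p$ be the complex span of the $p_\alpha$. Let $L_l\subset\Omega$ be the field generated over $\mathbb C$ by the $(y_i)_\alpha$ with $|\alpha|\le l$, and put $L=\bigcup L_l$. This field contains every $J_p$.

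**Lemma 5.** *There is an Euler derivation $E:L\to L$ that commutes with $d/dt$ and preserves each $J_p$. For each $p\in R$ there is a non-zero polynomial $q$ with $q(E)\hat p=0$.*

*Proof.* Fix $l$. The vector $w(t)=((y_i)_\alpha(t))_{|\alpha|\le l}$ is a trajectory of a polynomial vector field, namely the prolongation of $\partial$ to $l$-jets of maps. Its Zariski closure $X$ has function field $L_l$ and is invariant under the local flow. Since $w(t)$ is a smooth point of $X$ for some arbitrarily small $t$, so is $w(0)$.

A tangent vector to $X$ at $w(0)$ is tangent to an analytic arc in $X$. This arc consists of $l$-jets of maps into $Y$, which I write in coordinates as $u\mapsto\psi_\epsilon(u)$ with $\psi_0$ the identity. The flow carries it to the $l$-jets of $y(\psi_\epsilon(u),t)$, which still lie in $X$.

Differentiation at $\epsilon=0$ therefore defines a derivation $L_l\to L_{l+1}$ that commutes with $d/dt$. It sends $p_\alpha$, for $|\alpha|\le l$, to a linear combination of the $p_\beta$. A basis of the tangent space gives $\dim X$ such derivations. They are independent at $t=0$, so they form an $\Omega$-basis of $\operatorname{Der}(L_l,\Omega)$.

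By Proposition 1, the Euler derivations of $L_l$ that commute with $d/dt$ form a non-empty finite-dimensional affine space, and each is of the kind just constructed. Restriction makes these spaces an inverse system. The images in each term stabilize by dimension, so the inverse limit is non-empty. Take $E$ in it.

Finally, $\hat p$ satisfies an algebraic differential equation, because $L_0$ has finite transcendence degree. Also $\mathbb C[E]\,\hat p\subset J_p$, and $v\le\tau$ on the non-zero elements of $J_p$ by Lemma 4. Proposition 2 now supplies $q$. ∎

### 3.3. Subvarieties of finite rank

An irreducible closed subvariety $Z\subset Y(\mathbb C)$ will be said to have *finite rank* if, for each $p\in R$, the restrictions $\partial^mp|_Z$, $m\geq0$, span a finite-dimensional space. It suffices to test $p\in R_0$, so the property is preserved by automorphisms of $\mathbb C$ over $k$.

The next lemma is modelled on Campana's quotient by chains of subvarieties [Cm]. Related arguments occur in the model theory of differential fields [PZ], [Ch].

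**Lemma 6.** *Through each generic point $w$ there is a subvariety $Z(w)$ of finite rank that contains all others through $w$. It is smooth at $w$. There is a finite tuple $c$ in $k(Y)$ such that, for every generic $w$, the variety $Z(w)$ is defined over $k(c(w))$ and $c$ is constant on it.*

*Proof.* Let $Z$ and $Z'$ have finite rank and contain $w$. I will find a subvariety of finite rank containing both. Fix $p\in R_0$, and let $V$ be the complex span of the $\partial^mp$.

*For each $l$, the elements of $V$ that vanish to order $l$ at every point of $Z$ have finite codimension in $V$.* To prove this, choose an algebraically closed field of definition $F\subset\mathbb C$ for $Z$, of finite transcendence degree over $k$. Let $w_1$ be a point of $Z$ generic over $F$. Then $w_1$ is generic in $Y$, and the numbers $\partial^mp(w_1)$ span a finite-dimensional space over $F$.

A regular vector field $\theta$ on $Y$, defined over $k$, acts on $k(w_1)$ and extends to a derivation of $\mathbb C$. On $F$ this derivation equals $\sum\theta(x_i)\,\partial/\partial x_i$, where the $x_i$ are a transcendence basis of $F$ over $k$. It therefore carries any finite-dimensional $F$-subspace of $\mathbb C$ into another one. By iteration, for fixed vector fields $\theta_1,\dots,\theta_j$ the functions $\theta_1\cdots\theta_j\partial^mp|_Z$ span a finite-dimensional space. Finitely many such vector fields generate the tangent sheaf, which proves the assertion.

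Next, spread $(w,Z')$ into a family over $\bar k$. This gives an irreducible variety $T$, a dominant map $\pi:T\to Y$, and subvarieties $Z'_b\ni\pi(b)$ for $b\in T$, such that $(w,Z')$ corresponds to a point $b_0$ generic over $\bar k$. After shrinking $T$, both $\pi$ and the family are flat, and each $Z'_b$ is irreducible.

Let $T_1$ be an irreducible component of $\pi^{-1}(Z)$ through $b_0$. By flatness, $T_1$ dominates $Z$, and the total space of the family over $T_1$ is irreducible. The closure $Z''$ of its image in $Y$ is thus irreducible and contains $Z$ and $Z'$.

Since $V|_{Z'}$ is finite dimensional, there is an $l$ such that any element of $V$ vanishing to order $l$ at $w$ vanishes on $Z'$. By conjugation, the same $l$ works for $(\pi(b),Z'_b)$ whenever $b$ is generic in $T$. Such $b$ are dense in $T_1$. Hence an element of $V$ that vanishes to order $l$ along $Z$ vanishes on $Z''$. By the assertion above, $Z''$ has finite rank.

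A point has finite rank, so I may now take $Z(w)$ to be of maximal dimension among the subvarieties of finite rank through $w$. It contains all the others. By uniqueness, $w\mapsto Z(w)$ commutes with automorphisms over $k$. In particular all the $Z(w)$ have the same dimension, so $Z(w')=Z(w)$ for generic $w'\in Z(w)$. Choosing $w'$ in the smooth locus of $Z(w)$ and conjugating $w'$ to $w$ shows that $Z(w)$ is smooth at $w$.

Finally, the coefficients of the reduced Gröbner basis of the ideal of $Z(w)$ are fixed by all automorphisms over $k(w)$. They therefore have the form $c(w)$ for a tuple $c$ in $k(Y)$, and the same tuple serves for every generic $w$. Since $c(w')=c(w)$ at the generic points $w'$ of $Z(w)$, it is constant on $Z(w)$. ∎

**Lemma 7.** *The components of $c$ satisfy $E\hat c_i=0$.*

*Proof.* Let $t$ be good. For $p\in R$ the functions $E^j\hat p$ lie in $J_p$, so they are entire. The formula
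$$p\ \longmapsto\ \sum_{j\ge0}(E^j\hat p)(t)\,\frac{\epsilon^j}{j!}$$
defines a ring homomorphism, which extends to $\mathbb C[Y]\to\mathbb C[[\epsilon]]$ because $\hat s(t)\ne0$. Its kernel defines an irreducible subvariety $Z_1$ through $\phi_t(z)$.

With $q$ as in Lemma 5, the images of all the $\partial^mp$ are annihilated by $q(d/d\epsilon)$, because $E$ commutes with $d/dt$. So $Z_1$ has finite rank, and $Z_1\subset Z(\phi_tz)$.

Write $c_i=a/b$ with $a,b\in R_0$. Then $a-\hat c_i(t)\,b$ vanishes on $Z_1$. Taking the coefficient of $\epsilon$ shows that $\hat b\,E\hat a-\hat a\,E\hat b$ vanishes at $t$. There are uncountably many good $t$, so it vanishes identically. ∎

### 3.4. An invariant inner product

Fix $p\in R_0$, and now let $V$ be the real span of the $\partial^mp$. Let $w$ be a generic real point. The variety $Z(w)$ is defined over $\mathbb R$ and smooth at $w$, so its smooth real points are Zariski dense in it.

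The elements of $V$ are bounded on these points, and the supremum over them is a norm on the finite-dimensional space $V|_{Z(w)}$. Its unit ball contains a unique ellipsoid of maximal volume, by John's theorem [J]. Let $\|\cdot\|_w$ be the Euclidean norm on $V|_{Z(w)}$ defined by this ellipsoid.

In a basis chosen among the $\partial^mp$, the unit ball is a semialgebraic set defined over $k(c(w))$. By uniqueness and the Tarski–Seidenberg theorem, the matrix of the ellipsoid is algebraic over this field. Thus
$$\|g\|_w^2\ \text{ is algebraic over }k(c(w))\text{ for every }g\text{ in the }k\text{-span of the }\partial^mp. \tag{2}$$

Put $Z=Z(z)$. For $g\in R$ and real $t$, the series for $g(\cdot,t)$ converges pointwise on $Z(\mathbb R)$, and its partial sums lie in the finite-dimensional span of the $\partial^mg|_Z$. Its sum is therefore an element $g_t$ of that span.

**Lemma 8.** *If $t$ is good and $g\in V$, then $\|g\|_{\phi_t(z)}=\|g_t\|_z$.*

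*Proof.* The map $g\mapsto g_t$ is a ring homomorphism $R\to\mathbb R[Z]$ with $s_t(z)\ne0$. Hence $\phi_t$ is given on $Z(\mathbb R)$ by a real rational map that is regular at $z$.

The closure of its image has finite rank, because every $(\partial^mg)_t$ lies in the span of the $\partial^jg|_Z$. So this closure lies in $Z'=Z(\phi_tz)$. In the same way, $\phi_{-t}$ gives a rational map from $Z'$ to $Z$, regular at $\phi_t(z)$. By the group law the two maps are inverse.

A real birational map identifies dense open subsets of the smooth real loci. Thus $g\mapsto g_t$ induces an isomorphism $V|_{Z'}\to V|_Z$ that preserves the supremum norms. It therefore preserves the ellipsoids. ∎

### 3.5. End of the proof

For $g\in V$ and real $t$, put $A_g(t)=\|g_t\|_z^2$. This function is real and bounded.

Since $Z$ is irreducible and smooth at $z$, every linear functional on $V|_Z$ is a finite combination of derivatives at $z$. So the coordinates of $g_t$ in an orthonormal basis belong to $J_g$, and $A_g\in\mathcal B\cap L$.

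Suppose that $g$ is in the $k$-span of the $\partial^mp$. By (2) and Lemma 8, for each good $t$ there is a monic polynomial with coefficients in $k(c)$ whose specialization at $\phi_t(z)$ vanishes at $A_g(t)$. There are only countably many such polynomials, so one of them works for uncountably many $t$, and hence identically. Thus $A_g$ is algebraic over $k(\hat c)$. By Lemma 7, $EA_g=0$.

Since $E$ is an Euler derivation, either $A_g=0$ or $v(A_g)=0$. The spectrum of a real function is symmetric, so the spectrum of $A_g$ lies in $\{0\}$. Thus $A_g$ is a bounded polynomial, that is, a constant. By polarization,
$$\|g_t\|_z=\|g\|_z\qquad\text{for all }g\in V\text{ and }t\in\mathbb R. \tag{3}$$

Now take $M>\dim V|_Z$. There are real numbers $\kappa_m$, not all zero, such that $g=\sum_{m<M}\kappa_m\partial^mp$ vanishes on $Z$. By (3), every $g_t$ vanishes on $Z$. Evaluation at $z$ gives
$$\sum_{m<M}\kappa_m\,\hat p^{(m)}(t)=0\qquad\text{for all }t.$$
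Hence $H_M(p)$ vanishes at $z$. It belongs to $R_0$ and $z$ is generic, so $H_M(p)=0$. This proves Theorem 2, and with it Theorem 1. ∎

## 4. Consequences and examples

### 4.1. Flat minimal submanifolds

By Takahashi's theorem [T], an isometric immersion $f$ of an $n$-manifold into $S^N$ is minimal exactly when $\Delta f=nf$. Extend $(\,,)$ complex bilinearly. Comparing Fourier coefficients in Theorem 1 gives the following description.

**Corollary 1.** *The minimal isometric immersions of connected open subsets of $\mathbb R^n$ into $S^N$ are exactly the restrictions of the sums $\sum a_\xi e^{i\xi\cdot x}$ with at most $M(n,N)$ terms for which $|\xi|^2=n$, $a_{-\xi}=\overline{a_\xi}$, and*
$$\sum_{\xi+\eta=\zeta}(a_\xi,a_\eta)=\delta_{\zeta,0},\qquad -\sum_{\xi+\eta=\zeta}(a_\xi,a_\eta)\;\xi\otimes\eta=\delta_{\zeta,0}\,I\qquad\text{for all }\zeta\in\mathbb R^n.$$

For frequencies in a lattice, these are the equations studied in [LWX]. The corollary shows that they govern every local flat minimal submanifold. In the periodic case it adds a bound on the number of frequencies that is independent of the lattice and of the dimension of the eigenspace.

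### 4.2. Several eigenvalues and non-negative Ricci curvature

**Corollary 2.** *Let $u_1,\dots,u_m$ be real functions on a connected open set $U\subset\mathbb R^n$, with $\Delta u_a=\lambda_au_a$ for arbitrary real constants $\lambda_a$. If $\sum u_a^2=1$, then each $u_a$ is a trigonometric polynomial.*

*Proof.* Choose $\Lambda>0$ larger than every $\lambda_a$. The map $U\times\mathbb R\to S^{2m-1}$ with complex components $u_a(x)\exp(i\sqrt{\Lambda-\lambda_a}\,x_0)$ has eigenvalue $\Lambda$. Apply Theorem 1 and set $x_0=0$. ∎

**Corollary 3.** *Let $\Sigma$ be a closed connected Riemannian manifold. Every harmonic map $f:\mathbb R^n\times\Sigma\to S^N$ of constant energy density is a finite sum of terms $a\,e^{i\xi\cdot x}\varphi$, where $a\in\mathbb C^{N+1}$ and $\varphi$ is an eigenfunction of $\Sigma$.*

*Proof.* Expand $f=\sum F_j(x)\varphi_j$ in real eigenfunctions of $\Sigma$, orthonormal for the normalized volume, with eigenvalues $\mu_j$. Each $F_j$ is bounded and satisfies $\Delta F_j=(\lambda-\mu_j)F_j$. Its Fourier transform shows that $F_j=0$ when $\mu_j>\lambda$. Parseval's identity gives $\sum|F_j|^2=1$, and Corollary 2 applies. ∎

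By the Cheeger–Gromoll theorem [CG], the universal cover of every closed manifold of non-negative Ricci curvature has the form $\mathbb R^n\times\Sigma$, so Corollary 3 applies to it.

### 4.3. The role of the hypotheses

Continue the quaternionic product in the introduction to $n$ factors, alternating $\mathbf i$ and $\mathbf j$. As complex $2\times2$ matrices, its Fourier coefficients are products of rank-one orthogonal projections in which consecutive ranges are not orthogonal. None of them vanishes. Hence $M(n,3)\ge2^n$, and the bound must depend on $n$. The proof gives no explicit upper bound.

The target must be finite dimensional. The map $x\mapsto e^{i\xi\cdot x}$ into the unit sphere of $L^2(S^{n-1})$, with normalized measure, solves the same equations and has continuous spectrum.

The solution must also be real. If $h$ is any non-vanishing holomorphic function of $x_2+ix_3$, then $e^{ix_1}h$ and $e^{-ix_1}/h$ are eigenfunctions on $\mathbb R^3$ with eigenvalue $1$ and product $1$. They give a complex solution with two components that depends on an arbitrary function.

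Finally, Theorem 2 needs its hypothesis for a whole family of trajectories. The single function $(\sin t)/t$ is bounded, band-limited and differentially algebraic, but it is not a trigonometric polynomial.

### 4.4. Negative curvature

Bryant also points out in [Br2, §3.7] that, for $n\ge3$, it is unknown whether a domain in hyperbolic $n$-space carries a non-constant harmonic map of constant energy density into a finite-dimensional sphere. The present method does not decide this. For $K<0$ his identities force the derivatives of a solution to grow factorially, so the solution has complex singularities at a finite distance. The bound on the valuation given by Lemma 4 is then unavailable, and I do not know a substitute for it.
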